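\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Law}{Law}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\veps}{\varepsilon}
\newcommand{\Gap}{\mathcal G}
\newcommand{\Nor}{\mathsf N}
\newcommand{\one}{\mathbf 1}
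\newcommand{\Ot}{\widetilde{\mathcal O}}
\newcommand{\abs}[1]{\lvert#1\rvert}

\title[Posterior sampling at the cost of stochastic optimization]{Fenchel--Young Hypocoercivity and Posterior Sampling at the Cost of Accelerated Stochastic Optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Bayesian regression with $n$ observations, $d\le n$ parameters and a Gaussian prior. We show that the posterior can be sampled from a cold start, to total variation error $\veps$, in $\Ot(d(n+\sqrt{n\kappa}))$ expected arithmetic operations. Here $\kappa$ is the finite-sum condition number, and the dependence on $1/\veps$ is polylogarithmic. This matches the bound that accelerated variance-reduced methods attain for finding the posterior mode. Nothing is assumed about the design or the responses. The admissible losses include those of logistic, probit and linear regression, of every canonical generalized linear model with bounded variance function, and all smooth self-concordant losses.

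The sampler is a Hamiltonian flow driven by stored forces, which are renewed one observation at a time. Its analysis uses a kinetic transport inequality that charges a force error by its Fenchel--Young gap. This inequality gives entropy decay at the ballistic rate. It also leaves room for a one-sided friction, whose entropy dissipation pays for the simulation far from equilibrium.
\end{abstract}

\maketitle

\section{Introduction}

Momentum~\cite{Nesterov} and variance reduction~\cite{SAGA} are the two main sources of speed in first-order convex optimization. Their combined effect is best known for the regularized empirical risk
\begin{equation}\label{eq:U}
 U(x)=\frac\alpha2\abs x^2+\sum_{i=1}^n\phi_i(a_i\cdot x),\qquad x\in\RR^d,\qquad \abs{a_i}=1,\qquad 0\le\phi_i''\le L_i ,
\end{equation}
where the length of the $i$th data row and the $i$th response are absorbed into $\phi_i$. Put $\kappa=1+\alpha^{-1}\sum_iL_i$. Accelerated stochastic methods~\cite{SSZ,Katyusha} minimize $U$ to high accuracy in
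\begin{equation}\label{eq:erm}
 \Ot\bigl(d\,(n+\sqrt{n\kappa})\bigr)
\end{equation}
arithmetic operations, that is, in $\Ot(1+\sqrt{\kappa/n})$ passes over the data.

In this work we ask whether the Bayesian posterior $\pi\propto\e^{-U}$ can be sampled at the same cost. A single pass reveals all the data, so the question concerns running time and not oracle complexity.

In continuous time, the benefit of momentum is now well understood. Suppose that the potential is convex and that $\pi$ has log-Sobolev constant $\rho$. Then underdamped Langevin dynamics relaxes at rate $\sqrt\rho$ in $L^2$~\cite{CLW} and in entropy~\cite{Lu}. By the space-time logarithmic Sobolev inequality of Li and Lu~\cite{LiLu}, it does so in every R\'enyi divergence. Li and Lu raise the question of converting these rates into complexity bounds. For \eqref{eq:U}, two obstructions stand in the way. First, a method that reads one row at a time applies a wrong force. The inequalities of \cite{LiLu,HWI} charge the squared norm of the error, which is far too large when many rows are nearly parallel. Second, a row has to be revisited at a rate proportional to the speed of $a_i\cdot x$. This speed is of order one at equilibrium, but after a cold start the entropy only bounds it by about $\sqrt d$.

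Earlier bounds fall short of \eqref{eq:erm}. General-purpose samplers pay one pass per gradient and depend on $\kappa_F=1+\alpha^{-1}\lVert\sum_iL_ia_ia_i^{\mathsf T}\rVert\in[\kappa/d,\kappa]$. Chen, Chewi, Rakhlin and Zhang~\cite{CCRZ} use $\Ot(\kappa_F^{2/3}d^{1/3})$ gradients. Square-root dependence on $\kappa_F$, multiplied by a power of $d$, is available from a warm start~\cite{CCLZ} or under a Lipschitz Hessian~\cite{BouRabee}. When $\kappa_F\le2$, $d^{o(1)}$ queries suffice if computation is free~\cite{OpenAI}. For regression models, Lee, Song and Vempala~\cite{LSV} obtain polylogarithmic dimension dependence under an incoherence condition on the design. The bounds for Gibbs and data-augmentation samplers in \cite{ALZ,AZ} are linear in a condition number; see also \cite{LeeZhang} and, for random designs, \cite{ChakZanella}. Variance-reduced Langevin schemes~\cite{Chatterji} cost powers of $d$ and $1/\veps$. The zigzag and bouncy particle samplers admit exact subsampling~\cite{ZigZag,BPS}, but Monmarch\'e and Wang~\cite{MW} show that their entropy need not decay exponentially, even for a Gaussian target.

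\subsection*{Main results}
We attain \eqref{eq:erm} for a class of losses that contains the standard smooth regression models with bounded curvature. The proof has three parts. In describing the first two, we choose units in which $\rho=1$.

\medskip
\noindent(1) \textbf{A kinetic inequality with Fenchel--Young action.}
For a convex function $U$, the Fenchel--Young gap of a vector $G$ at a point $x$ is
\begin{equation}\label{eq:gap}
 \Gap_U(x,G):=\sup_y\bigl\{U(x)+G\cdot(y-x)-U(y)\bigr\}=U(x)+U^*(G)-G\cdot x\ \ge0 .
\end{equation}
It is the least $\eta$ for which $G$ is an $\eta$-subgradient of $U$ at $x$. Let $\dot X_t=V_t$, where $V_t$ is a process with drift $-V_t-G_t$. It may jump and need not be Markov. Theorem~\ref{thm:FY} shows that $D(t)=\frac12W_2^2(\Law(X_t),\pi)$ satisfies
\begin{equation}\label{eq:intro-FY}
 D''+D'+H_x\le2H_v+\EE\,\Gap_U(X_t,G_t),
\end{equation}
where $H_x$ is the relative entropy of the position and $H_v$ is that of the velocity given the position. For the exact force, this is the comparison inequality of \cite{HWI}, and our proof uses the Brenier-map argument of \cite{Lu,LiLu,HWI}. The gain lies in the last term. It is subadditive over the summands of $U$, so each force error is measured against the curvature of its own loss. The angles between the rows then play no role.

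\medskip
\noindent(2) \textbf{Entropy decay and a length bound for lazy Hamiltonian dynamics.}
We store one number $\lambda_i\approx\phi_i'(a_i\cdot x)$ per observation and follow the explicitly solvable flow
\[
 \dot x=v,\qquad \dot v=-\alpha x-\sum_i\lambda_ia_i .
\]
The $\lambda_i$ are auxiliary variables of an extended Gibbs measure. Each is renewed at a rate proportional to $\abs{a_i\cdot v}/\ell_i$, where $\ell_i$ is the distance over which $\phi_i$ is nearly affine. The new value is biased in the direction of motion, and this bias cancels the effect of the lag. We also apply a one-sided \emph{brake} to any row that moves much faster than it would at equilibrium. The brake force is an approximate subgradient, so \eqref{eq:intro-FY} tolerates it. Theorem~\ref{thm:decay} proves that the relative entropy $H$ decays like $\e^{-t/12}$, up to a negligible remainder, and that
\begin{equation}\label{eq:intro-length}
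 \EE\int_0^T\sum_i\frac{\abs{a_i\cdot V_t}}{\ell_i(a_i\cdot X_t)}\ud t=\Ot\bigl(H(0)+T(n+\sqrt{n\kappa})\bigr).
\end{equation}
Thus the initial entropy, which is of order $d$, enters the number of renewals additively.

\medskip
\noindent(3) \textbf{Sampling at the cost of optimization.}
A tree of $\ell^1$ sketches finds the next row to be renewed in $\Ot(d)$ operations. This gives Theorem~\ref{thm:main} and Corollary~\ref{cor:main}: the posterior can be sampled from a cold start at the cost \eqref{eq:erm}. For example, take logistic or probit regression with prior $\Nor(0,I_d)$, arbitrary labels, and any design whose rows have root mean square length $R$. One posterior sample then costs
\[
 \Ot\bigl(nd\,(1+R)\bigr)
\]
operations. For bounded $R$ this is nearly linear in the size of the data, although $\kappa_F$ can be of order $n$.

\subsection*{Implications and discussion}
Once the mode is approximately known, $\alpha$ may be replaced by the log-Sobolev constant of the posterior in the definition of $\kappa$. The rate $\sqrt\rho$ of \cite{Lu,LiLu} is therefore realized by an algorithm, with no power of the dimension lost and with the full gain from variance reduction.

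Several ingredients have close relatives. The table of stored derivatives comes from SAGA~\cite{SAGA}. Treating it as an auxiliary random variable is in the spirit of the exchange algorithm~\cite{Exchange}. Solvable Hamiltonian flows corrected by jumps appear in \cite{Vanetti}, and entropy decay under complete velocity refreshment is proved in \cite{MW}. The brake is a saturated form of Hessian-driven damping~\cite{AABR}. Cauchy sketches are due to Indyk~\cite{Indyk}, and they are used for sampling in \cite{ACSS}.

The result has limits. It uses the rank-one structure of \eqref{eq:U} and a third-derivative condition, which excludes the Huber and hinge losses. We count operations on real numbers and do not optimize the logarithmic factors. We match the bound for accelerated stochastic optimization, and claim no lower bound on running time.

\section{Setting and preliminaries}\label{sec:setting}

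Throughout, $U$ is given by \eqref{eq:U} with $\alpha>0$, and $\pi\propto\e^{-U}$. We assume $d\le n$; otherwise the bounds hold with $n$ replaced by $d$. The letter $\Nor$ alone denotes the standard Gaussian law in the appropriate dimension.

\begin{definition}[Scale and regularity of a loss]\label{def:regular}
Let $\phi\in C^3(\RR)$ satisfy $\inf\phi''>0$. Its \emph{scale} $\ell(s)$ is the unique positive solution of
\begin{equation}\label{eq:scale}
 \phi(s+\ell)+\phi(s-\ell)-2\phi(s)=1 .
\end{equation}
For $M\ge1$, we call $\phi$ \emph{$M$-regular} if $\ell\,\abs{\phi'''}\le M\phi''$ on $\RR$.
\end{definition}

Regularity is preserved by affine changes of variable, by adding affine functions, and by multiplying by constants $w\ge1$.

\begin{assumption}\label{ass:T2}
For a known $\rho\ge\alpha$, the inequality $W_2^2(q,\pi)\le\frac2\rho\KL(q\mid\pi)$ holds for all probability measures $q$.
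\end{assumption}

\begin{assumption}\label{ass:reg}
Every $\phi_i$ is $M$-regular and satisfies $\delta\le\phi_i''\le L_i$, for known constants $M$, $L_i$ and $\delta\in(0,\rho]$.
\end{assumption}

Assumption~\ref{ass:T2} follows from a logarithmic Sobolev inequality with constant $\rho$, and it always holds with $\rho=\alpha$; see \cite{OV}. Our bounds depend on $\delta$ only through its logarithm. We can therefore enforce $\phi_i''\ge\delta$ by adding a negligible quadratic. The next proposition, proved in Appendix~\ref{app:losses}, shows that the usual losses are then regular.

\begin{proposition}[Standard losses]\label{prop:losses}
Let $\phi\in C^3(\RR)$ satisfy $0\le\phi''\le L$ and be, up to an affine term, of one of the following types.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\phi(s)=\log\int\e^{ts}\,m(\mathrm dt)$ for a positive measure $m$ on $\RR$.
\item $\phi$ is self-concordant, that is, $\abs{\phi'''}\le2(\phi'')^{3/2}$.
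\item $\phi(s)=w\,\psi(bs+b')$ with $w\ge1$ and $b\ne0$, where $\psi$ is the logistic loss $\log(1+\e^t)$, the probit loss $-\log\Nor((-\infty,t])$, or the pseudo-Huber loss $\sqrt{1+t^2}$.
\end{enumerate}
Then for every $\delta>0$ the function $\phi(s)+\delta s^2/2$ is $C\log(2+L/\delta)$-regular, with $C$ universal.
\end{proposition}

\begin{remark}[Model of computation]
We charge unit cost for real arithmetic, elementary functions, scalar uniform and Gaussian random variables, and evaluations of $\phi_i',\phi_i'',\phi_i'''$ and $\ell_i$. Evaluating $\ell_i$ means solving the monotone scalar equation \eqref{eq:scale}. This is the same kind of primitive as the scalar proximal step of dual coordinate methods~\cite{SSZ}. The derivative $\ell_i'$ is given by \eqref{eq:ellprime} below.
\end{remark}

\begin{lemma}[Approximate subgradients of a loss]\label{lem:scale}
Let $\phi$ be $M$-regular with $\delta\le\phi''\le L$, and put $r=\ell/M$. With all functions evaluated at $s$, the following hold.
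\begin{enumerate}[label=\textup{(\roman*)}]
\item $\ell\in C^1(\RR)$, $\abs{\ell'}\le1$, and $L^{-1/2}\le\ell\le\delta^{-1/2}$.
\item $\Gap_\phi(s,\phi'\pm y)\le\ell y$ whenever $0\le y\le(1\mp\ell')/(2\ell)$.
\item $r^2\phi''\le8$, and $\Gap_\phi(s,\phi'+y)\le y^2/\phi''$ whenever $\abs y\le r\phi''/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The left side of \eqref{eq:scale} lies between $\delta\ell^2$ and $L\ell^2$. Set $J_\pm=\abs{\phi'(s\pm\ell)-\phi'(s)}>0$. The implicit function theorem gives
\begin{equation}\label{eq:ellprime}
 \ell'=\frac{J_--J_+}{J_-+J_+},
\end{equation}
which proves (i). By convexity and \eqref{eq:scale}, $1\le\ell(J_++J_-)$. Hence
\[
 \frac{1\mp\ell'}{2\ell}=\frac{J_\pm}{\ell(J_++J_-)}\le J_\pm .
\]
For $0\le y\le J_\pm$, the supremum defining $\Gap_\phi(s,\phi'\pm y)$ is attained between $s$ and $s\pm\ell$. It is therefore at most $\ell y$, which is (ii).

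For (iii), we have $\abs{(\log\phi'')'}\le1/r$ and $r(s+\zeta)\ge r(s)-\abs\zeta$. Integrating gives $\phi''(s+\zeta)\ge\phi''(s)/2$ for $\abs\zeta\le r/2$. The second difference of $\phi$ with step $r/2\le\ell$ is thus at least $r^2\phi''/8$, and it is at most $1$. If $\abs y\le r\phi''/4$, the supremum is attained at some $s+\zeta$ with $\abs\zeta\le r/2$. It is then at most $\sup_\zeta(y\zeta-\phi''\zeta^2/4)=y^2/\phi''$.
\end{proof}

We will also use the entropy inequality $\int h\ud q\le\KL(q\mid q')+\log\int\e^h\ud q'$ for probability measures $q,q'$.

\section{The kinetic inequality with Fenchel--Young action}\label{sec:FY}

In this section $U$ may be any $C^2$ function whose Hessian lies between two positive multiples of the identity. These two bounds do not enter the conclusion. For a process $(X_t,V_t)$ in $\RR^{2d}$, write
\[
 D(t)=\tfrac12W_2^2(\Law(X_t),\pi),\qquad H_x(t)=\KL(\Law(X_t)\mid\pi),\qquad H_v(t)=\EE\KL\bigl(\Law(V_t\mid X_t)\bigm|\Nor\bigr).
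\]

\begin{theorem}[Fenchel--Young inequality for kinetic paths]\label{thm:FY}
Let $X,V,b$ be progressively measurable processes on $[0,T]$ such that $X_t=X_0+\int_0^tV_s\ud s$ and $V_t-\int_0^tb_s\ud s$ is a c\`adl\`ag martingale. Let $G,R$ be measurable processes with
\begin{equation}\label{eq:drift}
 \EE\bigl[b_t+V_t+G_t+R_t\bigm|X_t\bigr]=0 .
\end{equation}
Assume that all moments of $X_t,V_t,b_t,G_t,R_t$, as well as $H_x(t)$ and $H_v(t)$, are bounded on $[0,T]$. Then $D$ is Lipschitz, $\abs{D'}\le D+H_v$ almost everywhere, and in $\mathcal D'((0,T))$
\begin{equation}\label{eq:FY}
 D''+D'+H_x\le2H_v+\EE\,\Gap_U(X_t,G_t)+\bigl(2D\,\EE\abs{R_t}^2\bigr)^{1/2}.
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: Regularization by a heavy-tailed kernel.}
Let $Z$ be independent of everything else, with density proportional to $(1+\abs z^2)^{-d-2}$. It is centered and has a finite second moment. Fix $\tau>0$, let $k$ be the density of $\tau Z$, and put $X^\tau_t=X_t+\tau Z$. The constants in Steps 1--3 may depend on $\tau$, $d$ and the process. We have
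\[
 \abs{\nabla^jk}\le C_jk,\qquad C^{-1}(1+\abs y)^{-2d-4}\le\frac{k(x-y)}{k(x)}\le C(1+\abs y)^{2d+4}.
\]
By the moment assumptions, the density $\varrho_t(x)=\EE k(x-X_t)$ of $X_t^\tau$ is comparable to $k$. For the same reason $\nabla\log\varrho_t$ and the fields
\[
 m_t(x)=\EE[V_t\mid X^\tau_t=x],\qquad \Sigma_t(x)=\operatorname{Cov}(V_t\mid X_t^\tau=x),\qquad \bar b_t(x)=\EE[b_t\mid X_t^\tau=x]
\]
are bounded, together with all their spatial derivatives, uniformly in $(t,x)$. The product rule for $k(x-X_t)V_t$ gives the balance laws
\[
 \partial_t\varrho+\divg(\varrho m)=0,\qquad \partial_t(\varrho m)+\divg\bigl(\varrho\,(m\otimes m+\Sigma)\bigr)=\varrho\bar b ,
\]
in time-integrated form at every $x$. So $m$ and $\nabla m$ are Lipschitz in $(t,x)$, and
\[
 \mathsf a:=\partial_tm+(m\cdot\nabla)m=\bar b-\varrho^{-1}\divg(\varrho\Sigma).
\]

\emph{Step 2: The second derivative of the distance.}
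Let $\nabla\varphi_t$ be the Brenier map from $\varrho_t$ to $\pi$, let $\xi_t=x-\nabla\varphi_t$, and let $D_\tau=\frac12W_2^2(\varrho_t,\pi)$. The flow $\Psi_h$ of $m$ from time $t$ to time $t+h$ carries $\varrho_t$ to $\varrho_{t+h}$. Hence
\begin{equation}\label{eq:competitor}
 D_\tau(t+h)\le\frac12\int\abs{\Psi_h-\nabla\varphi_t}^2\varrho_t ,
\end{equation}
with equality at $h=0$. Uniformly in $(t,x)$ we have $\Psi_h=x+hm_t+O(h^2)$. Therefore $D_\tau$ is semiconcave, and $D_\tau'=\int\xi\cdot m\,\varrho$ wherever it is differentiable.

Almost every $t$ is a Lebesgue point of $\partial_tm(x)$ for all $x$ simultaneously. Indeed, this holds on a countable dense set, and $\partial_tm$ is uniformly Lipschitz in $x$. At such $t$, we have $\Psi_h=x+hm_t+\frac{h^2}2\mathsf a_t+o(h^2)$ pointwise. Add \eqref{eq:competitor} for $h$ and $-h$, and use dominated convergence. Since the singular part of $D_\tau''$ is nonpositive, we obtain
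\begin{equation}\label{eq:accel}
 D_\tau''\le\int\bigl(\abs m^2+\xi\cdot\bar b\bigr)\varrho-\int\xi\cdot\divg(\varrho\Sigma)\qquad\text{in }\mathcal D'((0,T)).
\end{equation}

\emph{Step 3: The stress term.}
Let $A$ be the density of the absolutely continuous part of the nonnegative matrix measure $\nabla^2\varphi_t$. Integrate by parts against a spatial cutoff and discard the singular part. The cutoff can be removed because $\abs{\varrho\Sigma}+\abs{\divg(\varrho\Sigma)}\le C\varrho$ and $\xi\in L^2(\varrho)$. This gives
\[
 -\int\xi\cdot\divg(\varrho\Sigma)\le\int\bigl(\tr\Sigma-\tr(\Sigma A)\bigr)\varrho\le\int\bigl(\tr\Sigma-d-\log\det\Sigma-\log\det A\bigr)\varrho ,
\]
where the second step applies $y\ge1+\log y$ to the eigenvalues of $\Sigma A$. Gaussian laws maximize entropy at fixed covariance, and $V_t$ is independent of $X_t^\tau$ given $X_t$. By convexity of relative entropy,
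\begin{equation}\label{eq:maxent}
 \int\bigl(\abs m^2+\tr\Sigma-d-\log\det\Sigma\bigr)\varrho\le2\,\EE\KL\bigl(\Law(V_t\mid X^\tau_t)\bigm|\Nor\bigr)\le2H_v .
\end{equation}
In particular, $\abs{D_\tau'}\le2\sqrt{D_\tau H_v}\le D_\tau+H_v$. McCann's change of variables formula states that $\varrho=\pi(\nabla\varphi)\det A$ almost everywhere~\cite[Theorem 4.8]{Villani}. With $Y=\nabla\varphi_t(X_t^\tau)\sim\pi$, it yields
\[
 \int\varrho\log\det A=\KL(\varrho\mid\pi)-\EE U(X_t^\tau)+\EE U(Y).
\]

\emph{Step 4: The force term.}
By \eqref{eq:drift}, we have $\int\xi\cdot\bar b\,\varrho=-D_\tau'-\EE[(X_t^\tau-Y)\cdot(G_t+R_t)]$. Inserting this and Step 3 into \eqref{eq:accel} gives
\[
 D_\tau''+D_\tau'+\KL(\varrho\mid\pi)\le2H_v+\EE\bigl[U(X^\tau_t)+G_t\cdot(Y-X^\tau_t)-U(Y)\bigr]+\bigl(2D_\tau\EE\abs{R_t}^2\bigr)^{1/2}.
\]
The middle expectation is at most
\[
 \EE\,\Gap_U(X_t^\tau,G_t)=\EE\,\Gap_U(X_t,G_t)+\EE[U(X^\tau_t)-U(X_t)]=\EE\,\Gap_U(X_t,G_t)+O(\tau^2).
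\]
As $\tau\downarrow0$, $D_\tau\to D$ uniformly. Lower semicontinuity of relative entropy and Fatou's lemma give \eqref{eq:FY}. The bound on $D_\tau'$ passes to the limit as well.
\end{proof}

\section{The lazy Hamiltonian dynamics}\label{sec:dynamics}

From now on Assumptions~\ref{ass:T2} and~\ref{ass:reg} are in force. We rescale $x$ so that $\rho=1$. Then $\alpha,\delta\le1$ and $D\le H_x$. In these units we write
\[
 \kappa=1+\sum_iL_i,\qquad\text{so that}\qquad\nabla^2U\preceq\kappa I_d,\qquad\sum_i\sqrt{L_i}\le\sqrt{n\kappa}.
\]

\subsection{The process}
Fix an integer $p\ge1$ and set $K=4\sqrt p$. A state is $\omega=(x,v,\lambda)\in\RR^d\times\RR^d\times\RR^n$. Put $s_i=a_i\cdot x$ and $u_i=a_i\cdot v$. Functions attached to row $i$ are evaluated at $s_i$. Define
\[
 r_i=\frac{\ell_i}M,\qquad\sigma_i=\frac{r_i\phi_i''}{8K},\qquad z_i=\frac{\lambda_i-\phi_i'}{\sigma_i}.
\]
Lemma~\ref{lem:scale} and regularity give
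\begin{equation}\label{eq:sigma}
 \sigma_i^2\le\frac{\phi_i''}{8K^2},\qquad\sigma_i\le\frac1{Kr_i},\qquad\frac{\phi_i''}{\sigma_i}=\frac{8K}{r_i},\qquad\frac{\abs{\sigma_i'}}{\sigma_i}\le\frac2{r_i}.
\end{equation}
The extended Gibbs measure is the probability density
\[
 \mu(\omega)\propto\e^{-U(x)-\abs v^2/2}\prod_i\sigma_i^{-1}\e^{-z_i^2/2}.
\]
Under $\mu$, the position has law $\pi$, and $(v,z)$ is an independent standard Gaussian vector. Between jumps, the state follows the linear, volume-preserving flow
\begin{equation}\label{eq:flow}
 \dot x=v,\qquad\dot v=-F,\qquad\dot\lambda=0,\qquad\text{where }F=\alpha x+\sum_i\lambda_ia_i .
\end{equation}
Along this flow $\dot z_i=-u_i(\phi_i''+\sigma_i'z_i)/\sigma_i$, and therefore
\begin{equation}\label{eq:c}
 \frac{\mathrm d}{\mathrm dt}\log\mu=\sum_iu_ic_i(z_i),\qquad c_i(z):=\Bigl(\sigma_i+\frac{\phi_i''}{\sigma_i}\Bigr)z+\frac{\sigma_i'}{\sigma_i}(z^2-1).
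\end{equation}
Note that $\int c_i\ud\Nor=0$. By \eqref{eq:sigma}, $r_i\abs{c_i(z)}\le11\max\{K,\abs z\}^2$. Hence
\begin{equation}\label{eq:nu}
 \abs{u_ic_i(z)}\le\frac{\nu_i}2\max\Bigl\{1,\frac{z^2}{K^2}\Bigr\},\qquad\text{where }\nu_i:=10MK^3\,\frac{\abs{u_i}}{\ell_i}.
\end{equation}
Finally, define the brake force
\[
 f_i=\frac{1-\ell_i'\sgn u_i}{4\ell_i}\,\one_{\{\abs{u_i}\ge K+4\ell_i\}} .
\]

\begin{definition}[Lazy Hamiltonian dynamics]\label{def:process}
The process $\omega_t=(X_t,V_t,\Lambda_t)$ follows \eqref{eq:flow} and has three kinds of jumps.
\begin{enumerate}[label=\textup{(J\arabic*)}]
\item \emph{Renewal of row $i$.} With intensity $(\nu_i+u_ic_i(z'))\one_{\{\abs{z'}\le K\}}\Nor(\mathrm dz')$, replace $\lambda_i$ by $\phi_i'+\sigma_iz'$.
\item \emph{Brake of row $i$.} At rate $\beta_i=f_i/\abs{u_i}$ (zero if $f_i=0$), replace the component of $v$ along $a_i$ by an independent standard Gaussian.
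\item \emph{Refreshment.} At rate $1$, resample $(v,\lambda)$ from $\mu(\cdot\mid x)$.
\end{enumerate}
Initially $X_0\sim\Nor(\hat x,\kappa^{-1}I_d)$ for a given point $\hat x$, and $(V_0,\Lambda_0)\sim\mu(\cdot\mid X_0)$.
\end{definition}

By \eqref{eq:nu}, the intensity in (J1) is nonnegative and at most $\frac32\nu_i\Nor(\mathrm dz')$. Its total mass is at least $\nu_i/4$. Also $\beta_i\le\sqrt{L_i}$.

The process does not explode, and $\sup_{t\le T}\abs{\omega_t}$ has moments of all orders. To see this, generate the brakes by thinning Poisson processes of rates $\sqrt{L_i}$. Let $\Xi$ be the sum of the norms of the standard Gaussian vectors attached to the initial state, the refreshments and the brake proposals in $[0,T]$. Then $\Xi$ has all moments. Before explosion,
\[
 \abs{\Lambda_t}\le C\Bigl(1+\Xi+\sup_{s\le t}\abs{X_s}\Bigr),\qquad\abs{V_t}\le\Xi+\int_0^t\abs{F_s}\ud s .
\]
Gr\"onwall's lemma gives $\abs{\omega_t}\le C(1+\Xi)$, with a constant depending on all the data. The total jump rate is at most $C(1+\abs\omega)$, so the claim follows. In particular, Dynkin's formula applies to all the polynomially bounded functions used below.

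\subsection{Entropy balance}
Let $H(t)=\KL(\Law(\omega_t)\mid\mu)$. The chain rule gives $H=H_x+H_v+H_\lambda$, where $H_\lambda$ is the mean entropy, relative to $\Nor$, of $z$ given $(X_t,V_t)$.

Let $\mathsf d_i$ be the rate of gain minus the rate of loss of $\mu$ under (J1), divided by $\mu$, less the transport term $u_ic_i(z_i)$ of \eqref{eq:c}. Since $c_i$ has mean zero,
\begin{equation}\label{eq:defect}
\begin{aligned}
 \mathsf d_i&=(\nu_i+u_ic_i(z_i))\one_{\{\abs{z_i}\le K\}}-\int_{\abs z\le K}(\nu_i+u_ic_i)\ud\Nor-u_ic_i(z_i)\\
 &=\int_{\abs z>K}(\nu_i+u_ic_i)\ud\Nor-(\nu_i+u_ic_i(z_i))\one_{\{\abs{z_i}>K\}} .
\end{aligned}
\end{equation}
So the renewals compensate the lag exactly, apart from the truncation at $K$. Put
\[
 \mathcal B(t)=\frac14\,\EE\sum_if_i\abs{u_i},\qquad\mathsf e(t)=\sum_i\Bigl(\EE\abs{\mathsf d_i}+2\sqrt{L_i}\,\e^{-2p}\Bigr).
\]

\begin{lemma}[Entropy dissipation]\label{lem:balance}
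For $0\le s\le t$,
\begin{equation}\label{eq:balance}
 H(t)+\int_s^t\bigl(H_v+H_\lambda+\mathcal B\bigr)\le H(s)+\int_s^t\mathsf e .
\end{equation}
\end{lemma}

The proof is given in Appendix~\ref{app:balance}. We next estimate the Fenchel--Young action. The drift of $V_t$ is
\[
 b=-v-\alpha x-\sum_i(\lambda_i+f_i\sgn u_i)\,a_i .
\]
Let $\bar z_i=\EE[z_i\one_{\{\abs{z_i}\le K\}}\mid X_t,V_t]$. Then \eqref{eq:drift} holds with
\[
 G_t=\alpha X_t+\sum_i\bigl(\phi_i'+\sigma_i\bar z_i+f_i\sgn u_i\bigr)a_i,\qquad R_t=\sum_i\sigma_iz_i\one_{\{\abs{z_i}>K\}}\,a_i .
\]

\begin{lemma}[Dissipation controls the action]\label{lem:action}
We have $\EE\,\Gap_U(X_t,G_t)\le H_\lambda(t)+\mathcal B(t)$.
\end{lemma}

\begin{proof}
Take the supremum in \eqref{eq:gap} separately for each summand of $U$. The prior contributes zero. The gap is convex in its second argument, so
\[
 \Gap_U(X_t,G_t)\le\frac12\sum_i\Gap_{\phi_i}\bigl(s_i,\phi_i'+2\sigma_i\bar z_i\bigr)+\frac12\sum_i\Gap_{\phi_i}\bigl(s_i,\phi_i'+2f_i\sgn u_i\bigr).
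\]
Since $\abs{2\sigma_i\bar z_i}\le r_i\phi_i''/4$, Lemma~\ref{lem:scale}(iii) and \eqref{eq:sigma} bound the first term by $\sum_i2\sigma_i^2\bar z_i^2/\phi_i''\le\abs{\bar z}^2/2$. Lemma~\ref{lem:scale}(ii) bounds the second by $\sum_if_i\ell_i\le\frac14\sum_if_i\abs{u_i}$.

By symmetry, $\int\exp(y\,z\one_{\{\abs z\le K\}})\Nor(\mathrm dz)\le\e^{y^2/2}$ for all real $y$. Apply the entropy inequality, conditionally on $(X_t,V_t)$, to the function $\sum_i\bar z_iz_i\one_{\{\abs{z_i}\le K\}}$. This gives $\EE\abs{\bar z}^2/2\le H_\lambda$.
\end{proof}

For $T\ge1$, define the total length and the total truncation error by
\[
 \mathcal V=\EE\int_0^T\sum_i\frac{\abs{u_i}}{\ell_i}\ud t,\qquad\mathcal E=\int_0^T\bigl(\mathsf e(t)+\EE\abs{R_t}^2\bigr)\ud t .
\]
Both are finite. Renewals keep pace with the motion at any speed, so the stored forces stay accurate however large the entropy is. The next lemma makes this precise.

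\begin{lemma}[Truncation error]\label{lem:tails}
We have $\mathcal E\le16T\kappa\,\e^{-2p}\mathcal M$, where $\mathcal M=2nT+20MK^3\mathcal V$.
\end{lemma}

\begin{proof}
By \eqref{eq:sigma}, $\abs{\dot z_i}\le(8K+2\abs{z_i})\abs{u_i}/r_i$. The derivative of $z_i^{2p}$ along the flow is therefore at most
\[
 20pK(1+z_i^{2p})\frac{\abs{u_i}}{r_i}=\frac{\nu_i}8(1+z_i^{2p}).
\]
Let $m_p=\int z^{2p}\ud\Nor$, so that $1\le m_p\le(2p)^p\le\e^{-2p}K^{2p}$. Brakes do not change $z$. Adding the renewals and the refreshment, the generator $\mathcal L$ satisfies
\[
 \mathcal Lz_i^{2p}\le\frac{\nu_i}8(1+z_i^{2p})+\frac32\nu_im_p-\frac{\nu_i}4z_i^{2p}+m_p\le-\frac{\nu_i}8z_i^{2p}+(2\nu_i+1)m_p .
\]
We have $\EE\int_0^T\sum_i\nu_i=10MK^3\mathcal V\le\mathcal M/2$. Dynkin's formula then gives, for $t\le T$,
\begin{equation}\label{eq:tails}
 \EE\sum_i\Bigl(\frac{z_i(t)}K\Bigr)^{2p}+\frac18\,\EE\int_0^t\sum_i\nu_i\Bigl(\frac{z_i}K\Bigr)^{2p}\le\e^{-2p}\mathcal M .
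\end{equation}
From \eqref{eq:nu} and \eqref{eq:defect}, $\abs{\mathsf d_i}\le\frac32\nu_i\bigl(\e^{-2p}+(z_i/K)^{2p}\bigr)$. So $\EE\int_0^T\sum_i\abs{\mathsf d_i}\le13\e^{-2p}\mathcal M$. From the Cauchy--Schwarz inequality and \eqref{eq:sigma}, $\abs{R_t}^2\le\kappa\sum_i(z_i/K)^{2p}$. Altogether,
\[
 \mathcal E\le\e^{-2p}\bigl(13\mathcal M+2T\sqrt{n\kappa}+T\kappa\mathcal M\bigr)\le16T\kappa\,\e^{-2p}\mathcal M.\qedhere
\]
\end{proof}

\subsection{Decay and length}

\begin{theorem}[Ballistic decay and length bound]\label{thm:decay}
Let $0<\veps\le1/2$, $T\ge1$ and $H_0\ge\max\{1,H(0)\}$. Put
\[
 \mathcal V_0=16H_0+T\bigl(2K\sqrt{n\kappa}+8n\bigr)+n\log(\kappa/\delta),\qquad\theta=400\,T\kappa MK^3\e^{-2p},
\]
and suppose that $p$ is so large that $\theta\mathcal V_0\le\veps^2/16$. Then $\mathcal V\le2\mathcal V_0$, and
\begin{equation}\label{eq:decay}
 H(t)\le2\e^{-t/12}H_0+\frac{\veps^2}4\qquad\text{for }0\le t\le T .
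\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: The length.}
The brake may act in one direction only. The imbalance between the two directions is an exact derivative:
\[
 \frac{\abs{u_i}}{\ell_i}=\frac{\abs{u_i}-\ell_i'u_i}{\ell_i}+\frac{\mathrm d}{\mathrm dt}\log\ell_i(a_i\cdot X_t).
\]
If $\abs{u_i}\ge K+4\ell_i$, the first term on the right equals $4f_i\abs{u_i}$. Otherwise it is at most $2K\sqrt{L_i}+8$. The time integral of the second term is at most $\log(\kappa/\delta)$, by Lemma~\ref{lem:scale}(i). Lemma~\ref{lem:balance} gives $\int_0^T\mathcal B\le H_0+\mathcal E$. Summing over the rows, we obtain
\[
 \mathcal V\le\mathcal V_0+16\mathcal E .
\]
Since $2nT\le\mathcal V_0$, Lemma~\ref{lem:tails} now gives $\mathcal E\le\theta(\mathcal V_0+16\mathcal E)$. Here $\mathcal E$ is finite and $16\theta\le1/2$. Therefore $\mathcal E\le2\theta\mathcal V_0\le\veps^2/8$, and $\mathcal V\le2\mathcal V_0$.

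\emph{Step 2: The modified entropy.}
By Lemma~\ref{lem:balance}, $H$ is bounded on $[0,T]$, so Theorem~\ref{thm:FY} applies. We use Lemma~\ref{lem:action}, Young's inequality and $D\le H_x$ to get
\[
 (D'+D)'\le-\tfrac12H_x+2H_v+H_\lambda+\mathcal B+\EE\abs{R_t}^2 .
\]
Following \cite{Lu}, we add a transport corrector to the entropy and set $\mathcal H=H+\frac14(D'+D)$. The bound $\abs{D'}\le D+H_v$ gives $-H_v\le D'+D\le2H_x+H_v$. Hence $\frac34H\le\mathcal H\le\frac32H$ almost everywhere. Together with \eqref{eq:balance}, this yields
\[
 \mathcal H'\le-\tfrac18H+\mathsf e+\EE\abs{R_t}^2\le-\tfrac1{12}\mathcal H+\mathsf e+\EE\abs{R_t}^2\qquad\text{in }\mathcal D'((0,T)).
\]
Moreover, $\limsup_{s\downarrow0}H(s)\le H_0$ by \eqref{eq:balance}. Integrating, we find $H(t)\le2\e^{-t/12}H_0+\frac43\mathcal E$ for almost every $t$. Applying \eqref{eq:balance} along such times $s\uparrow t$ extends the bound to every $t$. This proves \eqref{eq:decay}.
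\end{proof}

\section{Sampling at the cost of optimization}\label{sec:complexity}

We now show that the running time can be made proportional to the length controlled in Theorem~\ref{thm:decay}. The following data structure samples a row according to its weighted speed without computing all $n$ speeds.

\begin{lemma}[Sketch tree]\label{lem:sketch}
Let $0<\eta<1/2$. There is a randomized data structure, holding weights $w_1,\dots,w_n>0$, that assigns to each $v\in\RR^d$ numbers $q_i\ge0$ with sum $S$. For any fixed $(w,v)$, with probability at least $1-\eta$,
\begin{equation}\label{eq:sketch}
 q_i\ge w_i\abs{a_i\cdot v}\quad\text{for all }i,\qquad S\le4\sum_iw_i\abs{a_i\cdot v}.
\end{equation}
Each of the following costs $O(d\log^4(2n/\eta))$ operations: changing one weight, computing $S$, computing one $q_i$, and drawing $i$ with probability $q_i/S$. Initialization costs $n$ times as much.
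\end{lemma}

\begin{proof}
Arrange the indices in a balanced binary tree of depth at most $J=\lceil\log_2(2n)\rceil$. Draw independent standard Cauchy variables $C_{ji}$ for $j\le k$ and $i\le n$. At the node with index set $B$, store the $k$ vectors $\sum_{i\in B}C_{ji}w_ia_i$. Their inner products with $v$ are independent, and each is distributed as $y_B=\sum_{i\in B}w_i\abs{a_i\cdot v}$ times a standard Cauchy variable.

Let $\hat y_B$ be the median of their absolute values. The absolute value of a standard Cauchy variable has median $1$ and positive continuous density there. By Hoeffding's inequality and a union bound, $k=O(J^2\log(2n/\eta))$ ensures that, with probability at least $1-\eta$,
\[
 \abs{\hat y_B-y_B}\le\frac{y_B}{4J}\qquad\text{at every node.}
\]
Descend from the root, choosing each child with probability proportional to its estimate, and uniformly if both estimates vanish. Let $P_i$ be the probability of reaching leaf $i$, and set $S=3\hat y_{\rm root}$ and $q_i=SP_i$. On the event above, $2y_{\rm root}\le S\le4y_{\rm root}$ and
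\[
 y_{\rm root}P_i\ge\Bigl(\frac{4J-1}{4J+1}\Bigr)^Jy_{\{i\}}\ge\frac12\,y_{\{i\}} .
\]
This is \eqref{eq:sketch}. Each operation touches $O(J)$ nodes, at cost $O(kd)$ per node.
\end{proof}

We state the main theorem in the original units.

\begin{theorem}[Sampling from an approximate mode]\label{thm:main}
Suppose that Assumptions~\ref{ass:T2} and~\ref{ass:reg} hold and that $d\le n$. Let $0<\veps\le1/2$, and put
\[
 \kappa_\rho=1+\frac1\rho\sum_iL_i,\qquad\Theta=\frac{2nM\kappa_\rho\,\rho^2}{\alpha\delta\veps}.
\]
Given a point $\hat x$ with $U(\hat x)\le\min U+n$, one can generate a random vector whose law is within total variation distance $\veps$ of $\pi$, using an expected number of operations at most
\begin{equation}\label{eq:cost}
 C\,M\,d\,\bigl(n+\sqrt{n\kappa_\rho}\bigr)\log^C\Theta ,
\end{equation}
where $C$ is universal. For any $\hat x$ and any outcome of the randomness, the algorithm halts within $O(1/\veps)$ times this bound.
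\end{theorem}

\begin{proof}
Normalize $\rho=1$, so that $\kappa_\rho$ is the constant $\kappa$ of Section~\ref{sec:dynamics}. In this proof $\Ot$ hides powers of $\log\Theta$.

\emph{Step 1: Parameters.}
We have $\EE U(X_0)\le U(\hat x)+d/2$ and $\int\e^{-U}\le\e^{-\min U}(2\pi/\alpha)^{d/2}$. Hence
\[
 H(0)\le H_0:=n+\frac d2\log\frac\kappa\alpha .
\]
Take $T=12\log(8H_0/\veps^2)$. The condition of Theorem~\ref{thm:decay} then holds with some $p=O(\log\Theta)$. So $H(T)\le\veps^2/2$, and by Pinsker's inequality the law of $X_T$ is within $\veps/2$ of $\pi$. Moreover,
\begin{equation}\label{eq:bounds}
 \mathcal V=\Ot(n+\sqrt{n\kappa}),\qquad\sup_{t\le T}H(t)=\Ot(n).
\end{equation}
It remains to simulate the process up to time $T$.

\emph{Step 2: Stages.}
We maintain $x$, $v$, $\lambda$ and $\sum_i\lambda_ia_i$. The flow \eqref{eq:flow} is a harmonic oscillator and can be advanced in $O(d)$ operations. Divide $[0,T]$ into \emph{stages}. A stage that starts with velocity $v$ and force $F$ ends at the next jump or after time $h=(1+\abs F+\abs v)^{-1}$, whichever comes first. At time $t\le h$ into the stage, the velocity is
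\[
 v\cos(\sqrt\alpha\,t)-F\alpha^{-1/2}\sin(\sqrt\alpha\,t).
\]
Since $\alpha\le1$, the velocity and the force each change by at most $1$ within a stage. The number of stages that last their full time is thus at most $\int_0^T(3+\abs{F_t}+\abs{V_t})\ud t$.

Let $x_*$ minimize $U$. Convexity gives $\frac12(U(x)+\min U)\ge U(\frac{x+x_*}2)$, and so $\int\e^{(U-\min U)/2}\ud\pi\le2^d$. The entropy inequality then yields
\[
 \EE\bigl[U(X_t)-\min U\bigr]\le2H+2d,\qquad\EE\bigl[\abs{V_t}^2+\abs z^2\bigr]\le4H+2(n+d).
\]
We also have $\abs{\nabla U}^2\le2\kappa(U-\min U)$ and $\abs{F-\nabla U}\le\sqrt\kappa\,\abs z$. So $\EE(\abs{F_t}+\abs{V_t})=\Ot(\sqrt{n\kappa})$. The expected number of jumps is at most $15MK^3\mathcal V+T(1+\sqrt{n\kappa})$. By \eqref{eq:bounds}, the expected number of stages is therefore at most a computable number $N=\Ot(M(n+\sqrt{n\kappa}))$.

\emph{Step 3: Thinning.}
Let $w_i$ be the value of $1/\ell_i$ at the latest renewal of row $i$, or at time $0$ if there has been none. Keep these weights in the tree of Lemma~\ref{lem:sketch}, with $\eta=\veps/(16N)$. In each stage, query the tree with the velocity at the start of that stage. Say that a \emph{failure} occurs when \eqref{eq:sketch} is false for such a query, or when $w_i\ell_i(a_i\cdot X_t)\notin[1/2,2]$ for some $i$.

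Before a failure, at all times of a stage,
\[
 \frac32\nu_i=15MK^3\frac{\abs{u_i}}{\ell_i}\le\bar\nu_i:=30MK^3\bigl(q_i+\sqrt{L_i}\bigr).
\]
We may therefore simulate by Poisson thinning~\cite{LewisShedler}. Propose renewals of row $i$ at the constant rate $\bar\nu_i$. At a proposal, draw $z'\sim\Nor$ and accept with probability $(\nu_i+u_ic_i(z'))\one_{\{\abs{z'}\le K\}}/\bar\nu_i$. Propose brakes at rate $\sqrt{L_i}$ and accept with probability $\beta_i/\sqrt{L_i}$. Indices with weights $\sqrt{L_i}$ are drawn from a precomputed table. A rejected proposal does not end the stage.

Each proposal and each stage costs $\Ot(d)$. Each refreshment costs $O(nd)$, and the initialization costs $\Ot(nd)$. Before a failure, \eqref{eq:sketch} gives $S\le4\sum_i(2\abs{u_i}/\ell_i+\sqrt{L_i})$ throughout the stage. So the expected number of proposals before a failure is $O(MK^3(\mathcal V+T\sqrt{n\kappa}))$. The expected work before a failure is therefore at most a computable number $W$ of the form \eqref{eq:cost}.

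\emph{Step 4: Failures are rare.}
For the analysis, consider an ideal algorithm that detects the first failure and then continues with any exact simulation method. Conditionally on the Cauchy variables, its trajectory has the law in Definition~\ref{def:process}. The trajectory is thus independent of the Cauchy variables. The stages, the weights and the queries are functions of the trajectory. Hence \eqref{eq:sketch} fails for some query with probability at most $N\eta=\veps/16$.

Next, $\abs{\frac{\mathrm d}{\mathrm dt}\log\ell_i}\le\abs{u_i}/\ell_i$, and row $i$ is renewed at rate at least $\nu_i/4$. If $w_i\ell_i$ leaves $[1/2,2]$, then the renewal intensity of row $i$ accumulated since $w_i$ was last set exceeds $\frac52K^3\log2\ge2p$. Each time $w_i$ is set, the conditional probability of this event is at most $\e^{-2p}$. So the total probability is at most
\[
 (n+15MK^3\mathcal V)\,\e^{-2p}\le\theta\mathcal V_0\le\veps/16 .
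\]

The actual algorithm does not test for failures. It caps acceptance probabilities at $1$, and it stops and returns $\hat x$ if it reaches $8W/\veps$ operations. By the two bounds above and Markov's inequality, it agrees with the ideal algorithm with probability at least $1-\veps/4$. Its error is therefore at most $3\veps/4$. Its expected cost is at most $W+(\veps/8)(8W/\veps)=2W$.
\end{proof}

To obtain $\hat x$, we use the Katyusha method with nonuniform sampling~\cite[Section 5]{Katyusha}. For \eqref{eq:U}, started at $0$, it returns a point with $\EE U(\hat x)-\min U\le\eta$ after
\begin{equation}\label{eq:katyusha}
 O\Bigl((n+\sqrt{n\kappa})\log\Bigl(2+\frac{U(0)-\min U}\eta\Bigr)\Bigr)
\end{equation}
iterations of cost $O(d)$ each. Here and below $\kappa=1+\alpha^{-1}\sum_iL_i$, as in the introduction.

\begin{corollary}[Bayesian regression from a cold start]\label{cor:main}
Let $U$ be given by \eqref{eq:U} with $d\le n$, where each $\phi_i$ is of one of the types in Proposition~\ref{prop:losses}. Let $0<\veps\le1/2$ and $\Delta=\abs{\nabla U(0)}^2/\alpha$. Then $\pi$ can be sampled to total variation error $\veps$ in an expected number of operations at most
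\[
 C\,d\,\bigl(n+\sqrt{n\kappa}\bigr)\log^C\frac{n\kappa(2+\Delta)}\veps ,
\]
where $C$ is universal.
\end{corollary}

\begin{proof}
Let $\delta=\alpha\veps^2/(8n(\Delta+d))$, and add $\delta s^2/2$ to every loss. Denote the new potential and posterior by $U_\delta$ and $\pi_\delta$. Strong convexity gives $\alpha\int\abs x^2\ud\pi\le2(\Delta+d)$. Since $U_\delta\ge U$,
\[
 \KL(\pi\mid\pi_\delta)\le\int(U_\delta-U)\ud\pi\le\frac{\delta n}2\int\abs x^2\ud\pi\le\frac{\veps^2}8 .
\]
So $\pi_\delta$ is within $\veps/4$ of $\pi$. By Proposition~\ref{prop:losses}, the new losses are $M$-regular with $M=O(\log(2+\alpha\kappa/\delta))$. The new condition number is at most $2\kappa$, and $U_\delta(0)-\min U_\delta\le\Delta/2$.

Apply \eqref{eq:katyusha} to $U_\delta$ with $\eta=\veps/4$. By Markov's inequality, its output satisfies $U_\delta(\hat x)\le\min U_\delta+n$ except with probability $\veps/4$. Then apply Theorem~\ref{thm:main} with $\rho=\alpha$ and accuracy $\veps/2$. The errors sum to at most $\veps$. By the last assertion of that theorem, the exceptional event changes the expected cost by at most a constant factor.
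\end{proof}

\appendix

\section{Proof of the entropy dissipation inequality}\label{app:balance}

\begin{proof}[Proof of Lemma~\ref{lem:balance}]
Let $\Phi_t$ be the flow \eqref{eq:flow}, and let $Q(\omega,\mathrm d\omega')$ be the total jump kernel. For a density $\varrho$, let $\mathcal Q\varrho$ be the associated gain term minus the loss term.

\emph{Step 1: The chain rule.}
Every jump resamples some orthogonal coordinates from a density and leaves the others fixed. So $\omega_t$ has a Lebesgue density, which we write as $g_t\mu$. The process $\Phi_{-t}\omega_t$ moves only by jumps, and its jump rate is integrable. Hence
\[
 (g_t\mu)\circ\Phi_t=g_0\mu+\int_0^t\mathcal Q(g_s\mu)\circ\Phi_s\ud s\qquad\text{in }L^1 .
\]
Choose a version of $g_t$ that is absolutely continuous along almost every characteristic. By \eqref{eq:c}, its derivative along the characteristic is $\mathcal Q(g\mu)/\mu-g\sum_iu_ic_i(z_i)$.

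For $j\ge1$, let $\log_j$ be the logarithm truncated to $[-j,j]$. Put $h_j(y)=\int_1^y\log_j$ and $P_j(y)=y\log_jy-h_j(y)$. Then $h_j$ is Lipschitz and $0\le h_j(y)\uparrow y\log y-y+1$. Moreover, $P_j(y)+1$ is the truncation of $y$ to $[\e^{-j},\e^j]$. Write $g'=g(\omega')$. The chain rule and Fubini's theorem give
\begin{equation}\label{eq:chain}
 \frac{\mathrm d}{\mathrm dt}\int h_j(g)\ud\mu=\iint g\,(\log_jg'-\log_jg)\,Q(\omega,\mathrm d\omega')\,\mu(\mathrm d\omega)-\int P_j(g)\sum_iu_ic_i(z_i)\ud\mu .
\end{equation}
We integrate over $[s,t]$ and let $j\to\infty$. The case $s=0$ is treated first, and it shows that $H$ is finite.

\emph{Step 2: Transport and renewals.}
Since $P_j'(y)=yh_j''(y)$, we have $g(\log_jg'-\log_jg)\le P_j(g')-P_j(g)$. By \eqref{eq:defect}, the renewals and the last term of \eqref{eq:chain} together contribute at most $\int P_j(g)\sum_i\mathsf d_i\ud\mu$. We have $\abs{P_j(g)}\le g+1$ and $\int\mathsf d_i\ud\mu=0$. By dominated convergence, this contribution tends to $\sum_i\EE\mathsf d_i$, also after integration in time.

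\emph{Step 3: Refreshment and brakes.}
For these kernels, the integrand in \eqref{eq:chain} is at most $g'$. This majorant is integrable, because the rates are bounded and the new coordinates are drawn from their conditional law under $\mu$. By the reverse Fatou lemma, it suffices to bound the integral of $g\log(g'/g)$, taken to be zero where $g=0$.

For the refreshment, let $\bar g(x)$ be the average of $g$ under $\mu(\cdot\mid x)$. Jensen's inequality bounds the integral by $\int g\log(\bar g/g)\ud\mu=-(H_v+H_\lambda)$.

For the brake of row $i$, the inequality $\log y\le y$ gives
\[
 g\log\frac{g'}g\le\e^{u_i^2/4}g'-\frac{u_i^2}4\,g .
\]
The second term contributes $-\frac14\EE[\beta_iu_i^2]=-\frac14\EE[f_i\abs{u_i}]$. Under $\mu$, the variable $u_i$ is a standard Gaussian, independent of the coordinates that the brake preserves. The first term thus contributes at most
\[
 \sqrt{L_i}\int_{\abs u\ge K}\e^{u^2/4}\,\Nor(\mathrm du)\le\sqrt{L_i}\,\e^{-K^2/8}\int\e^{3u^2/8}\,\Nor(\mathrm du)=2\sqrt{L_i}\,\e^{-2p}.
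\]
Summing the contributions proves \eqref{eq:balance}.
\end{proof}

\section{Regularity of the standard losses}\label{app:losses}

\begin{proof}[Proof of Proposition~\ref{prop:losses}]
Let $\ell$ be the scale of $\phi(s)+\delta s^2/2$. We must show that $\ell\abs{\phi'''}\le C\log(2+L/\delta)(\phi''+\delta)$.

(a) Fix $s$. Let $Y$ be $\ell$ times the centered version of a random variable with law $\e^{ts-\phi(s)}m(\mathrm dt)$. Then $\EE Y^2=\ell^2\phi''$ and $\EE Y^3=\ell^3\phi'''$. By \eqref{eq:scale}, $\EE\e^Y\,\EE\e^{-Y}\le\e$. Both factors are at least $1$, so $\EE\e^{\abs Y}\le2\e$. Splitting at $\abs Y=y$ gives $\EE\abs Y^3\le y\,\EE Y^2+C\e^{-y/2}$. Since $\ell^{-2}\le L+\delta$,
\[
 \ell\abs{\phi'''}\le y\phi''+C\e^{-y/2}(L+\delta).
\]
Take $y=2\log(2+L/\delta)$.

(b) Adding a convex quadratic preserves self-concordance, so we may absorb it into $\phi$. The function $(\phi'')^{-1/2}$ is then $1$-Lipschitz. Thus $\phi''(s+\zeta)\ge\phi''(s)/(1+\abs\zeta\sqrt{\phi''(s)})^2$. With $y=\ell\sqrt{\phi''(s)}$, integrating twice gives $1\ge2(y-\log(1+y))$. Hence $y\le3/2$ and $\ell\abs{\phi'''}\le3\phi''$.

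(c) We claim that each of the three functions satisfies
\begin{equation}\label{eq:tame}
 (1+\abs t)\,\abs{\psi'''(t)}\le C\,\psi''(t)\log\bigl(\e+1/\psi''(t)\bigr).
\end{equation}
Since $\psi''>0$, only large $\abs t$ needs attention. For the logistic loss, $\abs{\psi'''}\le\psi''\le\e^{-\abs t}$. For the pseudo-Huber loss, $\abs{\psi'''}/\psi''=3\abs t/(1+t^2)$.

For the probit loss, put $h=-\psi'$. Then $\psi''=h(t+h)$ and $\psi'''=h(1-(t+h)(t+2h))$. As $t\to+\infty$, we get $\abs{\psi'''}/\psi''\sim t$ and $\log(1/\psi'')\sim t^2/2$. For the other tail, note that up to a constant
\[
 \psi(t)=\frac{t^2}2-\log\int_0^\infty\e^{ty-y^2/2}\ud y .
\]
As $t\to-\infty$, the $k$th moment of the law proportional to $\e^{ty-y^2/2}\one_{\{y>0\}}$ is $O(\abs t^{-k})$. So $\psi''\to1$ and $\psi'''=O(\abs t^{-3})$. This proves \eqref{eq:tame}.

Let $\delta'=\delta/(wb^2)$. The scale of $\psi(t)+\delta't^2/2$ is $1$-Lipschitz by \eqref{eq:ellprime}. At $t=0$ it is bounded uniformly in $\delta'$, because $\psi$ is convex and not affine. So it is at most $C(1+\abs t)$. The function $y\log(\e+1/y)$ is increasing, and therefore the right side of \eqref{eq:tame} is at most $C(\psi''+\delta')\log(\e+1/\delta')$. It follows that $\psi+\delta't^2/2$ is $C\log(\e+1/\delta')$-regular. The invariance properties noted after Definition~\ref{def:regular} and the bound $wb^2\le CL$ complete the proof.
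\end{proof}

\begin{thebibliography}{99}

\bibitem{Katyusha} Z. Allen-Zhu, \emph{Katyusha: the first direct acceleration of stochastic gradient methods}, J. Mach. Learn. Res. \textbf{18} (2018), no. 221, 1--51.

\bibitem{ACSS} J. Alman, T. Chu, A. Schild and Z. Song, \emph{Algorithms and hardness for linear algebra on geometric graphs}, arXiv:2011.02466.

\bibitem{AABR} F. Alvarez, H. Attouch, J. Bolte and P. Redont, \emph{A second-order gradient-like dissipative dynamical system with Hessian-driven damping}, J. Math. Pures Appl. \textbf{81} (2002), 747--779.

\bibitem{ALZ} F. Ascolani, H. Lavenant and G. Zanella, \emph{Entropy contraction of the Gibbs sampler under log-concavity}, arXiv:2410.00858.

\bibitem{AZ} F. Ascolani and G. Zanella, \emph{Mixing times of data-augmentation Gibbs samplers for high-dimensional probit regression}, arXiv:2505.14343.

\bibitem{ZigZag} J. Bierkens, P. Fearnhead and G. Roberts, \emph{The Zig-Zag process and super-efficient sampling for Bayesian analysis of big data}, Ann. Statist. \textbf{47} (2019), 1288--1320.

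\bibitem{BouRabee} N. Bou-Rabee, \emph{Persistence pays: square-root condition-number dependence for Metropolis-adjusted kinetic Langevin Monte Carlo with a non-reversibly updated accept/reject uniform}, arXiv:2610.35781.

\bibitem{BPS} A. Bouchard-C\^ot\'e, S. J. Vollmer and A. Doucet, \emph{The bouncy particle sampler: a nonreversible rejection-free Markov chain Monte Carlo method}, J. Amer. Statist. Assoc. \textbf{113} (2018), 855--867.

\bibitem{CLW} Y. Cao, J. Lu and L. Wang, \emph{On explicit $L^2$-convergence rate estimate for underdamped Langevin dynamics}, Arch. Ration. Mech. Anal. \textbf{247} (2023), Paper No. 90.

\bibitem{ChakZanella} M. Chak and G. Zanella, \emph{Complexity of Markov chain Monte Carlo for generalized linear models}, arXiv:2512.12748.

\bibitem{Chatterji} N. Chatterji, N. Flammarion, Y.-A. Ma, P. Bartlett and M. Jordan, \emph{On the theory of variance reduction for stochastic gradient Monte Carlo}, Proc. ICML, 2018.

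\bibitem{CCLZ} F. Chen, S. Chewi, J. Lu and M. S. Zhang, \emph{Accelerated high-accuracy sampling from a warm start via the proximal bouncy particle sampler}, arXiv:2609.06905.

\bibitem{CCRZ} F. Chen, S. Chewi, A. Rakhlin and M. S. Zhang, \emph{Exact simulation of diffusions and improved algorithms for log-concave sampling}, arXiv:2608.05022.

\bibitem{SAGA} A. Defazio, F. Bach and S. Lacoste-Julien, \emph{SAGA: a fast incremental gradient method with support for non-strongly convex composite objectives}, Adv. Neural Inf. Process. Syst. \textbf{27} (2014).

\bibitem{Indyk} P. Indyk, \emph{Stable distributions, pseudorandom generators, embeddings, and data stream computation}, J. ACM \textbf{53} (2006), 307--323.

\bibitem{LeeZhang} H. Lee and K. Zhang, \emph{Fast mixing of data augmentation algorithms: Bayesian probit, logit, and lasso regression}, arXiv:2412.07999.

\bibitem{LSV} Y. T. Lee, Z. Song and S. S. Vempala, \emph{Algorithmic theory of ODEs and sampling from well-conditioned logconcave densities}, arXiv:1812.06243.

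\bibitem{LewisShedler} P. A. W. Lewis and G. S. Shedler, \emph{Simulation of nonhomogeneous Poisson processes by thinning}, Naval Res. Logist. Quart. \textbf{26} (1979), 403--413.

\bibitem{LiLu} B. Li and J. Lu, \emph{Space-time log-Sobolev inequality and hypocoercive hypercontractivity for underdamped Langevin dynamics}, arXiv:2605.25083.

\bibitem{HWI} B. Li and J. Lu, \emph{Space-time HWI inequalities and the Wasserstein current for kinetic equations}, arXiv:2611.04831.

\bibitem{Lu} J. Lu, \emph{A sharp hypocoercive entropy decay estimate for underdamped Langevin dynamics}, arXiv:2605.01933.

\bibitem{MW} P. Monmarch\'e and L. Wang, \emph{On the entropic convergence for piecewise deterministic samplers: speedup and obstruction}, arXiv:2606.26086.

\bibitem{Exchange} I. Murray, Z. Ghahramani and D. J. C. MacKay, \emph{MCMC for doubly-intractable distributions}, Proc. UAI, 2006.

\bibitem{Nesterov} Yu. Nesterov, \emph{A method of solving a convex programming problem with convergence rate $O(1/k^2)$}, Soviet Math. Dokl. \textbf{27} (1983), 372--376.

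\bibitem{OpenAI} OpenAI, \emph{Subpolynomial query complexity for well-conditioned log-concave sampling}, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem{OV} F. Otto and C. Villani, \emph{Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality}, J. Funct. Anal. \textbf{173} (2000), 361--400.

\bibitem{SSZ} S. Shalev-Shwartz and T. Zhang, \emph{Accelerated proximal stochastic dual coordinate ascent for regularized loss minimization}, Math. Program. \textbf{155} (2016), 105--145.

\bibitem{Vanetti} P. Vanetti, A. Bouchard-C\^ot\'e, G. Deligiannidis and A. Doucet, \emph{Piecewise-deterministic Markov chain Monte Carlo}, arXiv:1707.05296.

\bibitem{Villani} C. Villani, \emph{Topics in optimal transportation}, Grad. Stud. Math. 58, Amer. Math. Soc., 2003.

\end{thebibliography}

\end{document}
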